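\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\sn}{\mathsf s}
\newcommand{\cs}{\mathsf c}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}

\title[Discrete hypergeometric monodromy in $\Sp_4(\bR)$]{The discrete hypergeometric groups in $\Sp_4(\bR)$ with maximal unipotent monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

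\begin{document}

\begin{abstract}
We determine all real parameters for which a hypergeometric equation with maximal unipotent monodromy has discrete monodromy group in $\Sp_4(\bR)$.
They are those of the free products found by Brav--Thomas, Filip--Fougeron and Filip, and those of seven arithmetic lattices.
For all other parameters the group is dense.
In particular we decide which Galois conjugates of the cyclotomic groups of Filip and Fougeron are discrete.

The main tool is an extension of Shimizu's lemma to non-integral, Zariski dense, discrete subgroups of $\Sp_{2g}(\bR)$ containing a transvection. It is proved by an entropy argument.
\end{abstract}

\maketitle
\noindent\hrulefill
\tableofcontents
\noindent\hrulefill

\section{Introduction}

For the Gauss hypergeometric equation, the discrete monodromy groups in $\operatorname{PSL}_2(\bR)$ are classical: besides the triangle groups there is a short list of exceptions, see Knapp \cite{Kn}.
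In higher rank the Zariski closures were found by Beukers--Heckman \cite{BH}, but discreteness is much less understood.

The most studied family consists of the symplectic equations of rank $4$ with a maximally unipotent point.
Fourteen of its members have integral monodromy.
Seven of these are thin by Brav--Thomas \cite{BT}, and seven are arithmetic by Singh--Venkataramana \cite{SV} and Singh \cite{Si}.
Filip and Fougeron \cite{FF} found an infinite sequence of discrete groups $\Gamma_N$ in the family, with projective image $\bZ/N*\bZ$.
Filip \cite{Fi} then obtained a larger list from a Hodge-theoretic sufficient condition.
In this text we prove the converse: there are no other discrete groups in the family.

\subsubsection*{The family}
For real numbers $0<\mu_1\le\mu_2\le\frac12$, let $\Gamma(\mu_1,\mu_2)\subset\Sp_4(\bR)$ be the monodromy group of
\[
\vartheta^4-z(\vartheta+\mu_1)(\vartheta+\mu_2)(\vartheta+1-\mu_2)(\vartheta+1-\mu_1),\qquad \vartheta=z\partial_z .
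\]
It is generated by the local monodromies $R$ at infinity and $T$ at $1$.
The groups of \cite{FF} are $\Gamma_N=\Gamma(\frac{N-3}{2N},\frac{N-1}{2N})$ for $N\ge4$.

\begin{theoremintro}[Discrete or dense]\label{thm:main}
The group $\Gamma(\mu_1,\mu_2)$ is discrete if and only if one of the following holds:
\begin{enumerate}
\item[(i)] $\mu_2=\frac12$;
\item[(ii)] $(\mu_1,\mu_2)=(\frac{N-a}{2N},\frac{N-1}{2N})$ for integers $3\le a<N$ with $a$ odd;
\item[(iii)] $(\mu_1,\mu_2)$ is one of $(\frac16,\frac16)$, $(\frac16,\frac14)$, $(\frac16,\frac13)$, $(\frac14,\frac14)$, $(\frac14,\frac13)$, $(\frac13,\frac13)$, $(\frac1{10},\frac3{10})$.
\end{enumerate}
For all other parameters it is dense in $\Sp_4(\bR)$ in the usual topology.

Its projective image is $\langle R\rangle*\langle T\rangle\cong\bZ*\bZ$ in case \textup{(i)}, and $\langle R\rangle*\langle T\rangle\cong\bZ/N*\bZ$ in case \textup{(ii)}. In case \textup{(iii)} it is an arithmetic lattice.
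\end{theoremintro}

\begin{proof}
Cases (i) and (ii) are due to \cite{BT,FF,Fi}, and Proposition~\ref{prop:pingpong} gives a short proof for them.
The groups in (iii) are the seven arithmetic ones of \cite{SV,Si}.
In Section~\ref{sec:comp} we show that no other group in the family is discrete.
All the groups are Zariski dense by \S\ref{sss:zariski}, so the Lie algebra of the closure is an ideal of $\mathfrak{sp}_4(\bR)$.
Hence those which are not discrete are dense.
\end{proof}

\subsubsection*{Galois conjugates}
Filip and Fougeron suspected that the Galois conjugates of $\Gamma_N$ are in general not discrete.
This is true, with one systematic exception.

\begin{corollaryintro}[Conjugates of the cyclotomic groups]
Let $N\ge6$. If $3\mid N$, then $\Gamma_N$ is the only discrete group among its $\varphi(2N)/2$ Galois conjugates.
Otherwise exactly one other conjugate is discrete, namely case \textup{(ii)} with $a$ the integer of the form $(2N\pm1)/3$.
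All the remaining conjugates are dense.
\end{corollaryintro}

\begin{proof}
In the conjugate indexed by $j\in(\bZ/2N)^\times/\pm1$, the matrix $-R$ has eigenvalues $e^{\pm i\pi j/N}$, $e^{\pm3i\pi j/N}$ and projective order $N$.
These sets of eigenvalues are distinct because $9\not\equiv\pm1 \pmod{2N}$.
By Theorem~\ref{thm:main}, the conjugate is discrete exactly when $j\equiv\pm1$ or $3j\equiv\pm1\pmod{2N}$.
\end{proof}

\subsubsection*{Discrete groups with a transvection}
The obstruction to discreteness that we use exists in every dimension.
Let $(V,\omega)$ be a real symplectic space of dimension at least $4$, and write $T_v(p)=p+\omega(v,p)v$.
Suppose $\Gamma\subset\Sp(V)$ contains $T_u$ with $u\neq0$, and let $\Delta=\pm\Gamma u$ be the set of \emph{vanishing cycles}.
Call $\Gamma$ \emph{non-integral} if $\omega(v,w)^2\notin\bZ$ for some $v,w\in\Delta$.
Fix a norm $\|\cdot\|_u$ on $V/\bR u$.

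\begin{theoremintro}[Transversality]\label{thm:trans}
Suppose $\Gamma$ is discrete, Zariski dense and non-integral.
Then $\omega(u,w)\ne0$ for all $w\in\Delta\setminus\{\pm u\}$.
Moreover, for every $\eta>0$, all $w\in\Delta$ with $\|w\|_u$ large enough satisfy
\[
|\omega(u,w)|\ge\|w\|_u^{1-\eta}.
\]
\end{theoremintro}

This asymptotic statement implies explicit inequalities.
Put $H_v=v^\perp/\bR v$.
If $\omega(v,w)\neq0$, then $\{v,w\}^\perp$ maps isomorphically to both $H_v$ and $H_w$.
This defines a \emph{holonomy} map $m_{w,v}\colon H_v\to H_w$.

\begin{theoremintro}[Holonomy inequality]\label{thm:hol}
Keep the assumptions of Theorem~\ref{thm:trans}.
Let $v_0,\dots,v_n\in\Delta$ with $v_i\neq\pm v_{i-1}$.
Let $g\in\operatorname{GL}(V)$ preserve $\Delta$, preserve $\omega$ up to sign, and send $v_n$ to $v_0$.
Then every eigenvalue $\lambda$ of $g\,m_{v_n,v_{n-1}}\cdots m_{v_1,v_0}$ on $H_{v_0}$ satisfies
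\[
|\lambda|\le\prod_{i=1}^n\frac{|\omega(v_{i-1},v_i)|}{2}.
\]
In particular, the chain $v,w,v$ gives $|\omega(v,w)|\ge2$ for all vanishing cycles $v\ne\pm w$.
\end{theoremintro}

\subsubsection*{Related work, and scope}
Shimizu's lemma \cite{Sh}, applied in the span of $v$ and $w$, says that in any discrete group $\omega(v,w)$ is zero or has absolute value at least $1$.
Theorem~\ref{thm:hol} is a higher rank counterpart.
Theorem~\ref{thm:trans} is in the spirit of the arithmeticity theorems of Oh \cite{Oh} and Benoist--Miquel \cite{BM}, which start from a lattice in a horospherical subgroup. We do not use those results.
Two ideas in its proof come from elsewhere.
The count of words in \S\ref{sss:words} is a form of Beardon's theorem \cite{Be} that a non-elementary Fuchsian group with a parabolic element has critical exponent greater than $\frac12$.
The entropy estimate \eqref{eq:slice} is an elementary instance of the subcritical multislicing principle of B\'enard--He \cite{BeHe}.

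We do not classify the discrete hypergeometric groups of higher rank, or those without a maximally unipotent point.

\section{The groups and their cones}

\paragraph{Outline of section}
In \S\ref{ss:model} we give a model for $\Gamma=\Gamma(\mu_1,\mu_2)$ which is valid for all parameters.
In \S\ref{ss:pp} we use it to treat cases (i) and (ii).

\subsection{Notation}\label{ss:model}

\subsubsection{Setup}
Put
\[
\phi_i=\pi-2\pi\mu_i,\qquad x_i=2+2\cos\phi_i,\qquad c=x_1+x_2,\qquad D=x_1x_2 ,
\]
so that $0<x_1\le x_2\le4$.
Let $\cA=\bR[x]/(x^2-cx+D)$ and $\bar x=c-x=D/x$.
For $h\in\cA$, let $[h]$ be the coefficient of $x$ when $h$ is written in the basis $1,x$.
Thus $[h]=(h(x_2)-h(x_1))/(x_2-x_1)$, to be read as $h'(x_1)$ when $x_1=x_2$. For example
\[
[x^{-1}]=-1/D,\qquad[1]=0,\qquad[x]=1,\qquad[x^2]=c .
\]
We regard $\sn_k=\sin k\phi/\sin\phi$ and $\cs_k=\cos k\phi$ as polynomials in $x=2+2\cos\phi$.

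\subsubsection{The generators}
Let $V=\cA\oplus\cA A$ be the commutative ring in which $A+A^{-1}=x-2$.
The formula $\omega(gA^j,hA^k)=[gh\,\sn_{k-j}]$ defines a symplectic form, invariant under multiplication by $A$.
Set $u=x$, $T=T_u$, $R=-A$ and $U=TR^{-1}$.
Since $x[xg]-xg=D[g]$ for $g\in\cA$, we find
\begin{equation}\label{eq:U}
U(g+hA)=(2g+D[g]-h)+gA .
\end{equation}
It follows that for all $i\in\bZ$
\begin{equation}\label{eq:w}
w_i:=U^iu=g_{i+1}+g_iA,\qquad g_i=ix+D\tbinom{i+1}3,\qquad \omega(u,w_i)=ci+D\tbinom{i+1}3 .
\end{equation}
In particular
\begin{equation}\label{eq:four}
w_{-2}=A^2u-cAu,\qquad w_{-1}=-Au,\qquad w_0=u,\qquad w_1=cu-A^{-1}u
\end{equation}
form a basis of $V$. As $w_i$ is cubic in $i$, the matrix $U$ is maximally unipotent.
The eigenvalues of $R$ are $e^{\pm2\pi i\mu_1},e^{\pm2\pi i\mu_2}$.
By Levelt's theorem \cite[Thm.~3.5]{BH}, two invertible matrices with coprime characteristic polynomials and a difference of rank one are determined by these polynomials up to simultaneous conjugation.
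Applied to $U$ and $R^{-1}$, it identifies $\langle R,T\rangle$ with $\Gamma$.

\subsubsection{Zariski density}\label{sss:zariski}
Identify $\mathfrak{sp}(V)$ with $\operatorname{Sym}^2V$.
The Lie algebra of the Zariski closure of $\Gamma$ contains the symmetric squares of the vectors \eqref{eq:four}.
No two of these vectors are orthogonal, so taking brackets gives their symmetric products as well.
Hence $\Gamma$ is Zariski dense.

\subsubsection{Integrality}\label{sss:int}
Put $d=2c+D$. The numbers $c$, $d$, $4d-5c$ and $c^2-d$ are the pairings of $u$ with $w_1,w_2,w_3$ and $A^2u$.
If their squares are integers, then $d$ is rational, hence so is $c$, and therefore $c,D\in\bZ$.
In that case the characteristic polynomial of $R$ is a product of cyclotomic polynomials.
So either $\mu_1,\mu_2\in\{\frac16,\frac14,\frac13,\frac12\}$, or $(\mu_1,\mu_2)$ is one of $(\frac15,\frac25)$, $(\frac18,\frac38)$, $(\frac1{10},\frac3{10})$, $(\frac1{12},\frac5{12})$.
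These fourteen pairs all appear in Theorem~\ref{thm:main}. For every other pair $\Gamma$ is non-integral.

\subsection{Ping-pong}\label{ss:pp}

As in \cite{BT,FF}, the players are simplicial cones.

\begin{proposition}[The free products]\label{prop:pingpong}
In cases \textup{(i)} and \textup{(ii)}, $\Gamma$ is discrete and its projective image is $\langle R\rangle*\langle T\rangle$.
\end{proposition}

\begin{proof}
Put $N=\infty$ in case (i), so that $N$ is always the projective order of $A$.
The cone $\cK\subset\cA$ spanned by $1$ and $x-c/2$ is closed under multiplication.
If $x_1<x_2$, it is defined by $h(x_2)\ge|h(x_1)|$.

We claim that $\sn_k\in\cK$ for $0\le k\le N$.
In case (i) this is the bound $|\sn_k(x_1)|\le k$, extended by continuity to $x_1=4$.
In case (ii) we have $\sn_N=0$ and $|\sn_k(x_1)|=|\sum_{j<k}\zeta^{aj}|$, where $\zeta=e^{2\pi i/N}$.
For $k<N$, replace each complete period in this sum by a different nontrivial coset of $\langle\zeta^a\rangle$ in $\langle\zeta\rangle$; both sum to zero.
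We obtain a sum of $k$ distinct $N$-th roots of unity.
Such a sum has largest modulus when the roots are consecutive, and that modulus is $\sn_k(x_2)$. This proves the claim.

Let $\cC^\pm\subset\mathbb P(V)$ be the interior of the image of $\{g\pm hA:g,h\in\cK\}$. These two sets are disjoint. The formula
\[
A^k(g+hA)=-(g\sn_{k-1}+h\sn_k)+(g\sn_k+h\sn_{k+1})A
\]
gives $A^k\cC^+\subset\cC^-$ for $0<k<N$.
By \eqref{eq:U}, the conditions $g\in\cK$, $g-h\in\cK$ on $g+hA$ are preserved by $U$, and the new $h$ is the old $g$. So $U^k\cC^-\subset\cC^+$ for $k>0$.
Exchanging $g$ and $h$ preserves $\cC^\pm$ and conjugates $A,U$ to their inverses, which handles negative $k$.

Thus every nonempty reduced word in $\langle A\rangle*\langle U\rangle$ moves one of the open sets $A\cC^+$, $A^2\cC^+$, $U\cC^-$, $U^2\cC^-$ off itself.
The projective group is therefore discrete and equal to this free product. Finally $T=UR$.
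\end{proof}

\section{Transvections and holonomy}

\paragraph{Outline of section}
We deduce Theorem~\ref{thm:hol} from Theorem~\ref{thm:trans}.
In \S\ref{ss:charts} each vanishing cycle is given an affine chart.
In \S\ref{ss:holproof} we show that a large eigenvalue would send vanishing cycles to infinity in that chart too quickly.

\subsection{Changing charts}\label{ss:charts}

For $v\in\Delta$ and $p\in\Delta\setminus\{\pm v\}$, let $\xi_v(p)$ be the class of $p/\omega(v,p)$ modulo $\bR v$.
It is defined by Theorem~\ref{thm:trans}, and lies in an affine space over $H_v$.
Let $w\in\Delta\setminus\{\pm v\}$, and let $y$ be the component of $p$ in $\{v,w\}^\perp$.
Then $\xi_v(p)-\xi_v(w)=y/\omega(v,p)$, and symmetrically with $v$ and $w$ exchanged.

Replacing $p$ by $T_v^kp$ changes neither $y$ nor $\omega(v,p)$. So if $y\neq0$, then
\begin{equation}\label{eq:chart}
\omega(w,T_v^kp)=\theta\,\omega(v,w)\,\omega(v,p),\qquad
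\xi_w(T_v^kp)-\xi_w(v)=\frac{m_{w,v}\big(\xi_v(p)-\xi_v(w)\big)}{\theta\,\omega(v,w)},
\end{equation}
where $\theta$ runs through a coset of $\bZ$ as $k$ varies.
We have $\theta\ne0$, since $T_v^kp\ne\pm w$.

\subsection{Proof of the holonomy inequality}\label{ss:holproof}

Let $\rho$ be the product in Theorem~\ref{thm:hol}, and let $\ell\colon H_{v_0}\to\bC$ be an eigenfunctional for $\lambda$.
For a functional $\ell'$ on $H_v$, put $\delta_v(\ell')=\sup_{p,p'}|\ell'(\xi_v(p)-\xi_v(p'))|$.
Since $\Delta$ spans $V$, we have $\delta_{v_0}(\ell)>0$.

\subsubsection{Finite width}
Use \eqref{eq:chart} with the value $\theta\in(0,1)$ and with $\theta-1$, and subtract.
As $\frac1\theta+\frac1{1-\theta}\ge4$, we get
\[
\delta_w(\ell')\ge\frac4{|\omega(v,w)|}\sup_p\big|\ell' m_{w,v}(\xi_v(p)-\xi_v(w))\big|\ge\frac2{|\omega(v,w)|}\,\delta_v(\ell' m_{w,v}).
\]
Along the chain this gives $\rho\,\delta_{v_0}(\ell)\ge|\lambda|\,\delta_{v_0}(\ell)$, which is the theorem if $\delta_{v_0}(\ell)<\infty$.

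\subsubsection{Infinite width}
Suppose $\delta_{v_0}(\ell)=\infty$ and $|\lambda|>\rho$.
Start from $p$ for which $\Xi(p)=|\ell(\xi_{v_0}(p)-\xi_{v_0}(v_1))|$ is very large.
Apply \eqref{eq:chart} along the chain, each time with $|\theta|\le\frac12$, and then apply $g$.
The result $p'\in\Delta$ satisfies
\[
\Xi(p')\ge\frac{|\lambda|}{\rho}\,\Xi(p)-O(1),\qquad 1\le|\omega(v_0,p')|\le\rho\,|\omega(v_0,p)|,
\]
where the lower bound $1$ is Shimizu's lemma.
Under iteration $\Xi$ grows at least exponentially, and $|\omega(v_0,\cdot)|$ at most exponentially.
Since $\|p\|_{v_0}\gtrsim|\omega(v_0,p)|\,\Xi(p)$, this contradicts Theorem~\ref{thm:trans}. \qed

\section{Computations with sign changes}\label{sec:comp}

\paragraph{Outline of section}
We assume that $\Gamma=\Gamma(\mu_1,\mu_2)$ is discrete but not listed in Theorem~\ref{thm:main}, and reach a contradiction.
After some reductions in \S\ref{ss:red}, we write out two instances of Theorem~\ref{thm:hol} in \S\ref{ss:two}.
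In \S\ref{ss:sign} we use them to constrain every sign change of the sequence $\omega(u,A^ku)$.
In \S\ref{ss:end} we find a sign change which violates the constraints.

\subsection{First reductions}\label{ss:red}

\subsubsection{Setup}
We have $x_2<4$, and $\Gamma$ is non-integral by \S\ref{sss:int}, so Theorems~\ref{thm:trans} and~\ref{thm:hol} apply.
Abbreviate
\[
P_k=\omega(u,A^ku)=[x^2\sn_k],\qquad S_k=[x\sn_k],\qquad Z_k=D[\cs_k],\qquad G=D(c-D/4).
\]
Since $u$ is invertible in $V$, we have $|P_k|\ge2$ unless $A^k=\pm1$. In particular $2\le c<8$.

\subsubsection{An invariant quadratic form}
Put $J=(A-A^{-1})/2$.
Then $A^k=\cs_k+\sn_kJ$, $J^2=-x(1-x/4)$, and $\omega(g+hJ,g'+h'J)=[gh'-hg']$.
Define
\[
\mathsf n(g+hJ)=g^2-h^2J^2\in\cA,\qquad q(v)=[\mathsf n(v)/x].
\]
We use the same letters for the associated bilinear forms.
The form $q$ is $A$-invariant.
It has signature $(2,2)$, because $g\mapsto[hg^2]$ has determinant $-h(x_1)h(x_2)$ in the basis $1,x$.

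The vectors $u$, $e_1=1$ and $e_2=\bar xJ$ form a $q$-orthogonal basis of the symplectic orthogonal $u^\perp$.
On them $q$ takes the values $1$, $-1/D$ and $-G/D$. Hence for $r=Fu+\alpha e_1+\beta e_2$ we have
\begin{equation}\label{eq:norm}
|r|^2:=\alpha^2+G\beta^2=D\big(F^2-q(r)\big),\qquad F=q(u,r).
\end{equation}

\subsubsection{The cubics}
Fix $k$. The vector $A^kw_i$ is a cubic polynomial in $i$, with leading coefficient $\frac D6A^k(1+A)$.
This coefficient is $q$-isotropic, so it is not proportional to $u$, and $\|A^kw_i\|_u\asymp|i|^3$ for large $i$.
By Theorem~\ref{thm:trans}, $\omega(u,A^kw_i)$ cannot be $O(i^2)$. So it has degree exactly $3$, that is,
\begin{equation}\label{eq:lead}
S_k+S_{k+1}\ne0\qquad\text{for all }k .
\end{equation}

\subsubsection{Real interpolation}\label{sss:interp}
If $x_1<x_2$, then $P_k=P(k)$ for the function
\[
P(t)=B_2\sin t\phi_2-B_1\sin t\phi_1,\qquad B_i=\frac{2x_i\cot(\phi_i/2)}{x_2-x_1}.
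\]
Since $\phi\cot(\phi/2)$ is decreasing, $\phi_2B_2>\phi_1B_1$, and so $B_2>B_1$.
The argument of $B_2e^{it\phi_2}-B_1e^{it\phi_1}$ has derivative between the two numbers $(\phi_2B_2\pm\phi_1B_1)/(B_2\pm B_1)$, which lie in $(0,\pi)$.
Therefore the zeros of $P$ are simple and more than $1$ apart, and $P>0$ on $(0,1]$.

\begin{lemma}[Range of parameters]\label{lem:range}
We have $x_1>x_2/5$, and $\phi_1/\phi_2$ is not an odd integer greater than $1$.
\end{lemma}

\begin{proof}
We may assume $x_1<x_2$. Then $A$ is elliptic, so by discreteness it has finite projective order $N$.
Write $\phi_1=a\pi/N$ and $\phi_2=b\pi/N$, where $0<b<a<N$ and $a\equiv b\pmod 2$.
The value $b=1$ is case (ii), which we have excluded.
If $b=2$ and $N$ is odd, then $\sn_{N-k}=-\sn_k$, and \eqref{eq:lead} fails at $k=(N-1)/2$.
So either $\gcd(b,N)>1$, and we put $k=N/\gcd(b,N)$, or $b\ge3$ is prime to $N$, and we take $kb\equiv1\pmod N$.
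In both cases $A^k\neq\pm1$ and $|\sin k\phi_2|\le\phi_2/3$. Thus
\[
2\le|P_k|\le\frac{\frac43x_2+2x_1\cot(\phi_1/2)}{x_2-x_1}.
\]
If $x_1\le x_2/5$, then $\cot^2(\phi_1/2)=x_1/(4-x_1)\le\frac14$, and the right side is at most $23/12$. This proves the first claim.

Suppose $\phi_1/\phi_2$ is an odd integer. Then $A^j=\pm1$ whenever $j\phi_2\in\pi\bZ$.
So $b$ is prime to $N$, and $|P_k|=P(s)$ with $s=1/b\le\frac13$.
Now $P(s)$ is a difference quotient of the function $x^{3/2}\sin(s\phi)/\sin(\phi/2)$ of $x$.
The ratio of sines decreases with $x$, so the derivative of this function is less than $3\cot(\phi/2)\sin s\phi<6s$.
Hence $|P_k|<2$, a contradiction.
\end{proof}

Recall that $(4-x_1)(4-x_2)>0$, and note that $(1+y)^4\le16y$ for $\frac15\le y\le1$. The lemma therefore gives
\begin{equation}\label{eq:cD}
\tfrac5{36}c^2\le D\le\tfrac14c^2\le2c,\qquad D\ge4c-16,\qquad c^4\le256D .
\end{equation}

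\subsection{Two holonomy inequalities}\label{ss:two}

\subsubsection{Holonomy of a rotation}
The vectors $e_1,e_2$ form a basis of $H_u$, with $\omega(e_2,e_1)=1$.
For $P_k\ne0$ let $m_k=m_{u,A^ku}\circ A^k=A^k\circ m_{A^{-k}u,u}$. Explicitly
\[
m_ky=A^ky-P_k^{-1}\omega(u,A^ky)\,A^ku .
\]
This map has determinant $1$, and $m_{-k}=m_k^{-1}$. From $A^k=\cs_k+\sn_kJ$ we get
\begin{align*}
P_k\,\omega(e_1,m_ke_1)&=P_k[\sn_k]-S_k^2,\\
P_k\,\omega(e_2,m_ke_2)&=P_k\big(G[\sn_k]-DS_k\big)+Z_k^2,\\
\omega(e_1,m_ke_2)&=-\omega(e_2,m_ke_1).
\end{align*}
For $k=1$ the first two right sides are $-1$ and $-G$. So $K=\frac c2(m_1-m_1^{-1})$ is given by
\[
Ke_1=e_2,\qquad Ke_2=-Ge_1 .
\]

\begin{proposition}[Vertex and edge inequalities]\label{prop:two}
If $P_k\neq0$, then
\begin{equation}\label{eq:vertex}
Z_k^2+GS_k^2-DP_kS_k\le\tfrac14c^2P_k^2-4 .
\end{equation}
Let $w,w'\in\Delta$ satisfy $\omega(w,w')=c$, and suppose $Q=\omega(u,w)$ and $Q'=\omega(u,w')$ have $QQ'<0$.
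Then the vector $r=w/|Q|+w'/|Q'|\in u^\perp$ satisfies
\begin{equation}\label{eq:edge}
|r|^2\le\tfrac1{16}c^4+1 .
\end{equation}
\end{proposition}

\begin{proof}
The reflection $\iota(g+hJ)=g-hJ$ negates $\omega$, fixes $u$, and conjugates $A,T$ to their inverses. So it preserves $\Delta$.
The maps $m_k\iota m_1^{\pm1}$ have determinant $-1$. By Theorem~\ref{thm:hol} their spectral radius is at most $\rho=c|P_k|/4$.
So their traces are at most $\rho-1/\rho$ in absolute value, and $|\tr(m_k\iota K)|\le c(\rho-1/\rho)$.
On the other hand
\[
\tr(m_k\iota K)=G\,\omega(e_1,m_ke_1)-\omega(e_2,m_ke_2)=-P_k^{-1}(Z_k^2+GS_k^2-DP_kS_k).
\]
This proves \eqref{eq:vertex}.

Put $M=|QQ'|\ge4$. The holonomy $m$ of the chain $u,w,w',u$ sends $y\in\{u,w\}^\perp$ to
\[
y+\frac{\omega(w',y)}c\Big(w-\frac Q{Q'}w'\Big)=y\pm\frac Mc\,\omega(r,y)\,r .
\]
Hence $|\tr(Km)|=M|r|^2/c$.
The maps $m_1^{\pm1}m$ have determinant $1$ and spectral radius at most $\rho=c^2M/16$.
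So $|\tr(Km)|\le c(\rho+1/\rho)$, that is, $|r|^2\le c^4/16+16/M^2$.
\end{proof}

\subsection{Constraints on a sign change}\label{ss:sign}

\subsubsection{Gram matrices}
Let $\mathsf a=J/(1-x/4)$, so that $\omega(v,v')=q(\mathsf av,v')$.
Put $\tilde q(v)=q(\mathsf av)=[\mathsf n(v)/(1-x/4)]$, which is also $A$-invariant.
With $t_i=i+\frac12$ and $\tau_i=i(i+1)$, formula \eqref{eq:w} gives
\[
\mathsf n(w_i,w_j)=t_it_j\,x\big(x+\tfrac D6\tau_i\big)\big(x+\tfrac D6\tau_j\big)+\big(1-\tfrac x4\big)\big(x+\tfrac D2\tau_i\big)\big(x+\tfrac D2\tau_j\big).
\]
Dividing by $x$ and applying $[\,\cdot\,]$ yields
\begin{equation}\label{eq:gram}
q(w_i)=1+c\tau_i+\tfrac D{12}\tau_i(\tau_i-2),\qquad q(w_{i-1},w_i)=1+c\big(i^2-\tfrac12\big)+\tfrac D{12}i^2(i^2-1).
\end{equation}
For $\tilde q$, put $E=16-4c+D>0$. For real $y,y'$ we have
\[
\Big[\frac{x(x+y)(x+y')}{1-x/4}\Big]=\frac{(16+4y-E)(16+4y'-E)}{E}-D .
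\]
It follows that $\tilde q(w_i,w_j)=c-\frac D4+\frac D2(i-j)^2+\ell_i\ell_j$, with $\ell_i=t_i(16-E+\frac23D\tau_i)/\sqrt E$. Since $c\ge D/4$,
\begin{equation}\label{eq:dual}
\tilde q(\alpha w_{i-1}+\beta w_i)\ge D\alpha\beta\qquad\text{for all }\alpha,\beta\in\bR.
\end{equation}
Note also that $q(w_i)>1$ for $i\neq0,-1$. For these $i$ we have $A^kw_i\neq\pm u$, hence $|\omega(u,A^kw_i)|\ge2$.

\begin{proposition}[No distant crossing]\label{prop:far}
For all $k$ and all $|i|\ge2$, the numbers $\omega(u,A^kw_{i-1})$ and $\omega(u,A^kw_i)$ have the same sign.
\end{proposition}

\begin{proof}
Suppose not. Take $w=A^kw_{i-1}$ and $w'=A^kw_i$ in Proposition~\ref{prop:two}, and put $M=|QQ'|$, $F=q(u,r)$ and $\nu=F^2-q(r)=|r|^2/D$.

By \eqref{eq:dual} we have $\tilde q(r)>0$. So there is $r'=\alpha w+\beta w'$ with $\tilde q(r,r')=0$ and $\omega(r',u)=1$.
Then $|\omega(r',r)|=c/M$. Also $-4M\alpha\beta\le(\alpha|Q|-\beta|Q'|)^2=1$, so $\tilde q(r')\ge-D/(4M)$ by \eqref{eq:dual}.

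The vectors $u$ and $\mathsf ar$ are $q$-positive and $q$-orthogonal, so $q$ is negative definite on their $q$-orthogonal complement.
That complement contains $r-Fu$ and $\mathsf ar'-u$. The Cauchy--Schwarz inequality for these two vectors gives
\[
(|F|-c/M)^2\le\nu\,\big(1+D/(4M)\big).
\]
Put $a=Mq(r)$, so that $F^2=\nu+a/M$. Expanding, we get $a+c^2/M\le2c|F|+D\nu/4$.
Now use $2c|F|\le c^2+F^2$, followed by \eqref{eq:edge} and \eqref{eq:cD}:
\begin{equation}\label{eq:upper}
a-\frac{a-c^2}M\le c^2+\nu+\frac{D\nu}4\le c^2+\frac{c^4}{64}+16.25+\frac1D .
\end{equation}

We bound the left side from below. Let $\lambda\le1$ be the smaller of $|Q/Q'|$ and $|Q'/Q|$, so that $M\ge4/\lambda$. By \eqref{eq:gram},
\[
a\ge(1+2c)\lambda^{-1}+(2+7c+2D)+(1+6c+2D)\lambda>c^2 .
\]
Using $c^2/4\ge D$ and $\lambda^2\le\lambda$, the left side of \eqref{eq:upper} is at least
\[
\big(1-\tfrac\lambda4\big)a+\lambda D\ge3+11c+\big(2\lambda^{-1}+2.75\lambda-4.5\big)c+(2+2\lambda)D .
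\]
The first bracket on the right is positive, and $c\ge D/2$. Since $\lambda^{-1}+3.375\lambda-0.25>3.4$, we conclude that
\[
3+11c+3.4D\le c^2+\frac{c^4}{64}+16.25+\frac1D .
\]

If $2\le c\le5$, then $D\ge\frac59$, and we get $3+11c\le c^2+c^4/64+18.05$.
This fails at both endpoints, where $25>22.3$ and $58>52.9$.
If $5\le c\le8$, then $D\ge4c-16\ge4$, and we get $24.6c-51.4\le c^2+c^4/64+16.5$.
This also fails at both endpoints, where $71.6>51.3$ and $145.4>144.5$.
By convexity, both inequalities fail on their whole intervals.
\end{proof}

\begin{proposition}[Phases at a sign change]\label{prop:near}
Suppose $P_kP_{k+1}<0$. Then $x_1>1$. Moreover, for $(l,\varepsilon)=(k,-1)$ or for $(l,\varepsilon)=(k+1,1)$, with $\varsigma$ the sign of $P_l$, we have
\[
\varsigma P_{l+\varepsilon}\ge c|P_l|+2,\qquad \varsigma\sin l\phi_1>0,\qquad
\varepsilon\varsigma\,(x_1\cos l\phi_1+x_2\cos l\phi_2)>4-\tfrac12x_1 .
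\]
\end{proposition}

\begin{proof}
The cubic $Q_i=\omega(u,A^kw_i)$ has $|Q_i|\ge2$ at all integers, and changes sign between two consecutive ones.
By \eqref{eq:four}, its values at $-2,-1,0,1$ are $P_{k+2}-cP_{k+1}$, $-P_{k+1}$, $P_k$ and $cP_k-P_{k-1}$.
The middle two have the same sign. So Proposition~\ref{prop:far} gives $Q_0Q_1<0$ or $Q_{-2}Q_{-1}<0$, which is the first inequality.

Put $P=|P_l|\ge2$, $Y=\varsigma DS_l/2$, $Z=\varepsilon\varsigma Z_l$ and $W=\varepsilon\varsigma[x^2\cs_l]$.
Put also $C_i=\varepsilon\varsigma\cos l\phi_i$, $\varrho=x_1/x_2$ and $h=x_1/4$.
Since $\sn_{l\pm1}=\frac{x-2}2\sn_l\pm\cs_l$, the first inequality reads
\begin{equation}\label{eq:steep}
W-Y\ge(c/2+1)P+2,\qquad\text{where}\quad W=Z+x_1C_1+x_2C_2=\varrho Z+cC_2 .
\end{equation}
We have $4G/D^2=4/x_1+4/x_2-1\ge1/h$, so \eqref{eq:vertex} implies
\begin{equation}\label{eq:ellipse}
Z^2+(Y-hP)^2/h<(c^2/4+h)P^2 .
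\end{equation}
By Cauchy--Schwarz, for every real $\lambda$,
\begin{equation}\label{eq:CS}
\lambda Z-Y<\Big(\sqrt{(\lambda^2+h)(c^2/4+h)}-h\Big)P .
\end{equation}

Take $\lambda=1$. The square root is at most $c/2+2h$, because this amounts to $1+c^2/4\le2c+3h$, which follows from $h\ge c/4-1$ and $2\le c\le8$.
So $Z-Y<(c/2+h)P$, and \eqref{eq:steep} gives $x_1C_1+x_2C_2>(1-h)P+2\ge4-2h$. This is the third inequality.

The second expression for $W$ gives $\varrho Z-Y\ge(c/2+1)P+2-c\ge2P$.
Note that $\varrho c\le2x_1$.
If $x_1\le1$, then $c\le5$, and \eqref{eq:CS} gives $\varrho Z-Y<(1+\frac{25}{16}+\frac5{16})^{1/2}P<2P$. Hence $x_1>1$.
If $Y\ge2hP$, then $|Z|<cP/2$ by \eqref{eq:ellipse}, and $\varrho Z-Y<x_1P/2\le2P$.
Hence $0<x_1P-2Y=\varsigma x_1^2\,\sn_l(x_1)$, which is the second inequality.
\end{proof}

\subsection{The contradiction}\label{ss:end}

\subsubsection{The case $x_1=x_2$}
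Here $[\,\cdot\,]$ is a derivative, so $P_k=-Bk\cos k\phi_1+O(1)$ with $B>0$.
As $A$ has infinite order, $P_k\ne0$ for $k\neq0$. So there are sign changes with $k$ arbitrarily large.
At these, the first inequality of Proposition~\ref{prop:near} gives $c|\cos l\phi_1|\le1+o(1)$.
The third gives $c|\cos l\phi_1|>2$, a contradiction.

\subsubsection{The case $x_1<x_2$}
By Lemma~\ref{lem:range}, the number $\zeta=e^{i\pi(\phi_1/\phi_2-1)}$ is not $1$.
So $\zeta^n=-e^{i\chi}$ for some $n$ and some $|\chi|\le\pi/3$. With $\varsigma=(-1)^n$ we have
\[
\varsigma P(n\pi/\phi_2+s)=B_2\sin s\phi_2+B_1\sin(s\phi_1+\chi).
\]
This vanishes for some $s$ between $0$ and $-\chi/\phi_1$.
We obtain a zero $t_0$ of $P$ with $\varsigma\cos t_0\phi_2\ge\frac12$ and $\varsigma\cos t_0\phi_1\le-\frac12$. In particular $\varsigma P'(t_0)>0$.
It is not an integer, since otherwise $A^{t_0}=\pm1$ and the two cosines would be equal.
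By \S\ref{sss:interp}, $P$ takes opposite signs at the two integers next to $t_0$.

Apply Proposition~\ref{prop:near} there.
Replacing $t_0$ and $l$ by their negatives if necessary, we may assume $l>t_0$. Then $\varepsilon=1$ and $P_l$ has sign $\varsigma$.
The proposition gives $\varsigma\sin l\phi_1>0$ and $\varsigma\cos l\phi_1>-\frac12$.
So the argument of $\varsigma e^{it\phi_1}$ lies in $[\frac{2\pi}3,\frac{4\pi}3]$ at $t=t_0$, and in $(0,\frac{2\pi}3)$ modulo $2\pi$ at $t=l$.
As $l-t_0<1$, this forces $\phi_1>2\pi/3$, that is, $x_1<1$. But the proposition also gives $x_1>1$. \qed

\section{Shears and entropy}

\paragraph{Outline of section}
We prove Theorem~\ref{thm:trans}. This section is independent of Sections 2--4, and its notation is local.
In \S\ref{ss:shears}, three transvections act on an affine plane as shears along the sides of a triangle.
Non-integrality provides a second absolute value, for which they play ping-pong.
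In \S\ref{ss:moves} we construct many moves from one corner of the triangle to the next, available at most points.
In \S\ref{ss:entropy} we apply these moves at random, and obtain more vanishing cycles of a given size than discreteness allows.

\subsection{Three shears}\label{ss:shears}

\subsubsection{Setup}
The set $\Delta$ is Zariski dense in $V$.
By discreteness, $\Delta\cap\bR u=\{\pm u\}$.
A discrete group has polynomially many elements in a norm ball and $T_v$ determines $\pm v$, so a ball of large radius $L$ contains $L^{O(1)}$ vanishing cycles.

It suffices to rule out, for each $0<\eta<1$, a sequence of $w\in\Delta$ with
\begin{equation}\label{eq:bad}
L:=\|w\|_u\to\infty,\qquad0<|\omega(u,w)|\le L^{1-\eta}.
\end{equation}
Indeed, if $w'\in\Delta\setminus\{\pm u\}$ is orthogonal to $u$, and $v\in\Delta$ is orthogonal to neither, then $T_{w'}^kv$ is such a sequence.
Assume \eqref{eq:bad}. Applying a power of $T_u$, we may assume $\|w\|\asymp L$.
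Implied constants never depend on $L$.

\subsubsection{Barycentric coordinates}\label{sss:bary}
Take independent, pairwise non-orthogonal $u_1=u,u_2,u_3\in\Delta$.
Read indices modulo $3$, and put $\omega_{ij}=\omega(u_i,u_j)$ and $T_i=T_{u_i}$.
Define linear forms $z_i=\omega_{i+1,i+2}\,\omega(u_i,\cdot)$ and $h=z_1+z_2+z_3$.
Then $T_i^k$ fixes $z_i$ and $h$, and acts by
\[
z_{i+1}\mapsto z_{i+1}-kM_iz_i,\qquad z_{i+2}\mapsto z_{i+2}+kM_iz_i,\qquad M_i=\frac{\omega_{i,i+1}\,\omega_{i+2,i}}{\omega_{i+1,i+2}} .
\]
An element of $\langle T_i,T_{i+1}\rangle$ translates a given vector by an element of the span of $u_i,u_{i+1}$.
The length of this displacement is therefore comparable to the change in $(z_1,z_2,z_3)$.

We have $h=\omega(r,\cdot)$, where $r/\omega_{12}$ is the component of $u_3$ in $\{u_1,u_2\}^\perp$.
The vector $r$ spans the radical of $W=\operatorname{span}(u_1,u_2,u_3)$.
For a given $u_2$, finitely many choices of $u_3$ give vectors $r$ spanning $\{u_1,u_2\}^\perp$.
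So after passing to a subsequence we can fix $u_3$ with $|h(w)|\asymp L$.

\subsubsection{A second absolute value}
There are two cases.

In the \emph{archimedean case} some $\omega(v,v')^2$ with $v,v'\in\Delta$ is irrational.
Choose $u_2$ with $\omega_{12}^2=M_1M_2$ irrational, and a field automorphism $\sigma$ of $\bC$ which moves it.
Put $|y|'=|\sigma y|$ and $p=2$.

In the \emph{$p$-adic case} all these squares are rational.
Since $\omega(u_1,T_2u_3)=\omega_{13}+\omega_{12}\omega_{23}$, the $M_i$ of any triple are rational too.
Choose $u_2$ and a prime $p$ with $|\omega_{12}^2|_p>1$, and extend $|\cdot|_p$ to an absolute value $|\cdot|'$ on $\bC$.
We now change the triple inside $W$ so that all $|M_i|'$ become large; this only rescales $h$.
On $W/\bR r$ the element $g=T_1T_2$ has trace $2-\omega_{12}^2$, hence an eigenvalue with $|\lambda|'>1$, and $u_1$ is not an eigenvector.
So for $v=g^nu_1$, the vectors $\lambda^{-n}v$ converge, for $|\cdot|'$, to an eigenvector $\xi$ of $g$.
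Replacing $u_3$ by $T_1u_3$ if needed, we may assume $\xi$ is not proportional to $u_3$.
Then $\xi,T_1\xi,T_3^k\xi$ are pairwise independent for $k=1$ or $k=2$.
The triple $v,T_1v,T_3^kv$ spans $W$, and its three pairings have absolute value $\asymp(|\lambda|')^{2n}$.
Take $n$ large and move this triple back by $g^{-n}$.

In both cases the $M_i$ have a common sign. Replace all $T_i$ by a common power prime to $p$, which rescales the $M_i$, so that
\[
M_i\ge2,\qquad|M_i|'\ge100p^2 .
\]
A \emph{letter} is an element $T_i^k$ with $k\equiv1\pmod p$. Put $C_0=1+2p\max M_i$.

\subsubsection{Ping-pong for the second absolute value}\label{sss:pp2}
On the hyperplane $h=h(w)$ define
\[
\cR_i=\big\{\,|z_{i+1}|'\ge4\max(|z_i|',|h|')\,\big\}.
\]
On $\cR_i$ the ratio $|z_{i+2}|'/|z_{i+1}|'$ lies in $[\frac12,\frac32]$.
Hence the three sets are disjoint, and a letter $T_j^k$ maps $\cR_i$ into $\cR_j$ for $j\ne i$.
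In the archimedean case this holds for every $k\ne0$.
In the $p$-adic case the letter multiplies $\max_l|z_l|'$ by $|M_j|'$.

\begin{lemma}[Entering the ping-pong sets]\label{lem:enter}
After changing $w$ in its $\langle T_1,T_2,T_3\rangle$-orbit and relabelling the indices cyclically, we may assume
\[
w\in\cR_3,\qquad\|w\|\lesssim L,\qquad0<|z_1(w)/h(w)|\lesssim L^{-\eta}.
\]
\end{lemma}

\begin{proof}
Apply letters $T_1^{k_1},T_2^{k_2},\dots$ to $w$ in cyclic order.
Let $y_{n+1}$ be the value of $z_{n+1}/h$ after $n$ letters, and $y_0=z_3(w)/h(w)$. Then
\begin{equation}\label{eq:rec}
y_{n+1}=1-y_{n-1}-(1+k_nM_n)y_n .
\end{equation}
Allow only those exponents for which $|y_n|\le|y_{n+1}|\le C_0|y_n|$.
At each step two consecutive choices $k_n,k_n+p$ are allowed, and the resulting values of $y_{n+1}$ differ by $pM_ny_n$.
By \S\ref{sss:bary} the norm stays $O(L)$ for ten steps. So it suffices to reach $\cR_n$ after some $n\le10$ allowed letters.

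Suppose this never happens. Comparing the two choices gives $|pM_ny_n|'<8\max(|y_n|',1)$, hence $|y_n|'<1/p$ for $1\le n\le10$.
In the $p$-adic case \eqref{eq:rec} then gives $|M_2y_2|'=1$.
So the two values of $y_3$ are at distance $1/p$, contradicting $|y_3|'<1/p$.

In the archimedean case put $\epsilon=|y_1|$, which tends to $0$.
For $2\le n\le10$ we have $k_nM_ny_n=1+O(\epsilon)$, so $|k_n|\asymp1/\epsilon$.
Applying $\sigma$ to \eqref{eq:rec} gives first $|y_n|'=O(\epsilon)$ for $2\le n\le9$, and then
\[
\sigma(M_ny_n)=1/k_n+O(\epsilon^2)=M_ny_n+O(\epsilon^2)\qquad(3\le n\le8).
\]
Subtracting these relations for the two values of $y_{n+1}$ gives $\sigma(M_{n+1})\,\sigma(M_ny_n)=M_{n+1}M_ny_n+O(\epsilon^2)$ for $n=3,4,5$.
Hence $\sigma M_{n+1}=M_{n+1}+O(\epsilon)$.
For large $L$ this forces $\sigma$ to fix every $M_i$, contrary to its choice.
\end{proof}

\subsection{Moves between corners}\label{ss:moves}

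\subsubsection{Setup}
Let $n\ge4$ be an integer, to be chosen later. Put
\[
Q=\lfloor L^{\eta/(150n)}\rfloor,\qquad X=Q^{30},\qquad\Lambda=Q^{31}.
\]
Rescale the $z_i$ and $h$ by a common factor so that $h(w)=X$. The sets $\cR_i$ do not change.
In the plane $z_1+z_2+z_3=X$ consider the boxes
\[
B_i=\{1\le z_i\le C_0,\ 1\le z_{i+1}\le2\},
\]
each with area normalized to $1$.
Divide each box into a grid of $\Lambda^r\times\Lambda^r$ equal \emph{cells of level $r$}.
We say that a vector $v\in\langle T_1,T_2,T_3\rangle w$ \emph{sits in $B_i$} if its coordinates lie in $B_i$ and $v\in\cR_{i+1}$.
Implied constants are independent of $n$, except in the next lemma.

\begin{lemma}[An initial set]\label{lem:init}
For large $L$, every cell of level $n$ in $B_{2n}$ contains the coordinates of a vanishing cycle of norm $O_n(L)$ which sits in $B_{2n}$.
\end{lemma}

\begin{proof}
The preimage of any point of $B_{2n}$ under the letter $T_{2n+1}^{1-p}$ has coordinates $(z_{2n},z_{2n+1})=(y_{2n},y_{2n+1})$ which are positive and $\asymp1$.
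Run the recurrence \eqref{eq:rec}, with constant term $X$ in place of $1$, backwards from these values.
Choose $k_{2n},\dots,k_2\equiv1\pmod p$ so that $y_{j-1}\in[y_j,C_0y_j]$. Then $y_j\asymp1$ and $k_j\asymp X$.

Now add the solution $(\delta_j)$ of the homogeneous recurrence with $\delta_{2n+1}=0$ and $\delta_1=z_1(w)-y_1$.
It satisfies $|\delta_j|\lesssim X^{1-j}$.
By Lemma~\ref{lem:enter} we have $0<|z_1(w)|\lesssim X^{-4n}$, so some letter $T_1^{k_1}$ brings $z_2(w)$ within $O(X^{-4n})$ of $y_2+\delta_2$.
The remaining letters multiply this error by $O(X^{2n-1})$.
Thus $T_{2n+1}^{1-p}T_{2n}^{k_{2n}}\cdots T_1^{k_1}w$ has coordinates within $O(X^{1-2n})=o(\Lambda^{-n})$ of the given point.
It lies in $\cR_{2n+1}$ by \S\ref{sss:pp2}, and has norm $O_n(L)$ by \S\ref{sss:bary}.
\end{proof}

\subsubsection{Many short words}\label{sss:words}
Fix $i$, write $(a,b,e)=(z_i,z_{i+1},z_{i+2})$, and label the $T$'s and $M$'s accordingly.
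On the column $(a,b)$ we have $T_a^{-1}=\left(\begin{smallmatrix}1&0\\M_a&1\end{smallmatrix}\right)$ and $T_b=\left(\begin{smallmatrix}1&M_b\\0&1\end{smallmatrix}\right)$.
Since $M_a,M_b\ge2$, the usual ping-pong applied to the vector $(1,0)$ shows that these generate a free group, in which
\begin{equation}\label{eq:sanov}
\text{every element outside $\langle T_b\rangle$ has lower left entry of absolute value at least $1$.}
\end{equation}
For $\varepsilon=1,2$ let $g_\varepsilon=T_bT_a^{1-\varepsilon p}$.
These matrices have positive entries. The cone spanned by the rows of $g_1$ meets the cone spanned by the rows of $g_2$ only at $0$.

The positive matrices $T_a^{1-jp}T_b$, $j\ge1$, have norm $\asymp j$.
As the harmonic series diverges, we can fix finitely many of them and $s\in(1,2)$ such that the sum of their norms to the power $-s$ is at least $1$.
Multiply $T_a^{1-p}g_\varepsilon$ on the left by these matrices in all possible ways, stopping as soon as the norm exceeds $Q$.
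By submultiplicativity the resulting words satisfy $\sum_f\|f\|^{-s}\gtrsim1$.
So we can keep a set $\cF_\varepsilon$ of $\asymp Q^s$ of them.

Each $f\in\cF_\varepsilon$ begins and ends with a power of $T_a$, has $\gtrsim\log Q$ letters, and has all entries $\asymp Q$.
Let $f\neq f'$ be in $\cF_\varepsilon$, and apply \eqref{eq:sanov} to $f'f^{-1}$ and $f^{-1}f'$.
It shows that the second rows of $f,f'$ have determinant at least $1$ in absolute value, and so do their first columns.

Put $G=Q^{s-1}$. Let $q\asymp Q^\kappa$ be a power of $p$, where $\kappa>0$ is a constant so small that $q^2\le G$ and every $f$ has at least $\log_pq$ letters.

\subsubsection{Moves}\label{sss:movedef}
A \emph{move of type $\varepsilon$} is a word $\gamma=T_e^jT_b^kf$, with $f\in\cF_\varepsilon$ and $j,k\equiv1\pmod p$, for which $D_\gamma=B_i\cap\gamma^{-1}B_{i+1}$ is nonempty.
Write $f(a,b)=(a_1,b_1)$. In the coordinates $(a',b')=(z_{i+1},z_{i+2})$ of $B_{i+1}$, the move is
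\begin{equation}\label{eq:move}
b'=X-a_1-(1+kM_b)b_1,\qquad a'=b_1+jM_eb' .
\end{equation}
Hence $k\asymp X/Q$ and $-j\asymp Q$, and there are $O(Q^{32})$ moves.
A move preserves area, and its linear part and the inverse have norm $\asymp\Lambda$.
The linear part of $a'$ has norm $\asymp\Lambda$ and lies in the cone spanned by the rows of $g_\varepsilon$.
If $v$ sits in $B_i$ with coordinates in $D_\gamma$, then $\gamma v$ sits in $B_{i+1}$ and $\|\gamma v-v\|\lesssim L$.

\begin{lemma}[Tags]\label{lem:tags}
One can give each move one of $O(q)$ tags, in such a way that:
\begin{enumerate}
\item if $v,v'$ sit in $B_i$ and $\gamma v=\gamma'v'$, then $\gamma$ and $\gamma'$ have the same tag;
\item for fixed $j$ and $f$, the tag determines $k$ modulo $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the archimedean case, \S\ref{sss:pp2} shows that $\gamma v=\gamma'v'$ forces $j=j'$ and then $k=k'$. Take $k\bmod q$ as the tag.

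In the $p$-adic case, the ultrametric inequality gives $|f_{21}|'\ge\max(1,|f_{11}|')$.
For $v$ sitting in $B_i$, \S\ref{sss:pp2} gives $|b_1|'\ge q\max(|b|',|X|')$.
Put $t=1+kM_b+f_{11}/f_{21}\in\bQ$, so that $|t|'=|M_b|'$.
From \eqref{eq:move} and $a_1/b_1=f_{11}/f_{21}-b/(f_{21}b_1)$ we get $|b'/b_1+t|'\le1/q$.
So $a'/b'$ lies in the closed ball of radius $1/(q|M_b|')$ around $jM_e-1/t$. Take this ball as the tag, which gives (1).
The centres lie in a bounded subset of $\bQ_p$, so there are $O(q)$ tags.
Changing $k$ to $k'$ moves the centre by $|k-k'|'/|M_b|'$, which gives (2).
\end{proof}

\begin{lemma}[Pairwise independence]\label{lem:indep}
For $\nu=1,2$ consider a function $\varphi_\nu=(X+\alpha_\nu)/\beta_\nu$ on a box.
Here $\alpha_\nu$ is affine with coefficients $O(Q)$, and $\beta_\nu$ is linear with nonnegative coefficients and norm $\asymp Q$. Assume $|\det(\beta_1,\beta_2)|\ge1$.
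Let $J_\nu\subset\bR$ be the union of the translates of an interval by $\tau_\nu\bZ$, with $1\le\tau_\nu\le Q$, and let $d_\nu$ be its density.
Then the set $\{\varphi_1\in J_1,\ \varphi_2\in J_2\}$ has area $d_1d_2+O(Q^{-6})$.
\end{lemma}

\begin{proof}
Cut the box into rectangles with sides $\asymp Q^{-20}$.
The second derivatives of $(\varphi_1,\varphi_2)$ are $O(X)$, so on each rectangle this map is within $O(Q^{-10})$ of an affine map.
The rows of the derivative at $z$ are $-X\beta_\nu/\beta_\nu(z)^2+O(1)$, so it expands every vector by $\gtrsim XQ^{-3}$.
The affine image of the rectangle is thus a parallelogram containing a disc of radius $\gtrsim Q^7$.
The period rectangles of $J_1\times J_2$ which meet its boundary make up a proportion $O(Q^{-6})$ of it.
Enlarging or shrinking $J_\nu$ by $O(Q^{-10})$ changes $d_\nu$ by $O(Q^{-10})$.
\end{proof}

\begin{proposition}[Good cells]\label{prop:good}
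There is a set of \emph{good} cells of level $4$ in $B_i$, of total area $1-O(1/q)$, with the following properties.
Each good cell is assigned $\gtrsim G$ moves of each type, all mapping it into $B_{i+1}$.
For each tag and each cell of level $4$ in $B_{i+1}$, only $O(G/q)$ moves with that tag send into it a point of a good cell to which they are assigned.
\end{proposition}

\begin{proof}
We first work with one type $\varepsilon$.

\emph{Departures.} Fix a small constant $c_0>0$. For $f\in\cF_\varepsilon$ consider the event
\[
\frac{X-1-a_1-b_1}{M_bb_1}\in1+p\bZ+[0,c_0/Q]
\]
on $B_i$. When it holds, some $k$ puts $b'$ in $[1,2]$, and then some $j$ puts $a'$ in $[1,C_0]$.
By Lemma~\ref{lem:indep}, the number of these events that hold has mean $\asymp G$ and variance $O(G)$.
So outside a set of area $O(1/G)$, each point lies in $\gtrsim G$ of the sets $D_\gamma$.

\emph{Arrivals.} For a tag $\mathsf t$, let $N_{\mathsf t}$ be the sum of the indicator functions of the sets $\gamma D_\gamma$ with that tag.
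By \eqref{eq:move}, a point of $\gamma D_\gamma$ satisfies
\[
\frac{X-b'}{a'+|j|M_eb'}\in1+kM_b+I_f+qM_b\bZ,
\]
where $I_f$ is the interval with endpoints $f_{11}/f_{21}$ and $f_{12}/f_{22}$.
By Lemma~\ref{lem:tags}(2), this event depends only on $j$, $f$ and $\mathsf t$.
Let $Y$ be the number of pairs $(j,f)$ for which it holds.
The intervals $I_f$ have length $\asymp Q^{-2}$, so a point and a pair $(j,f)$ determine $k$, and $N_{\mathsf t}\le Y$.

The $I_f$ lie in a bounded set and have $\gtrsim Q^{-2}$-separated endpoints $f_{11}/f_{21}$, so the events with a given $j$ have bounded overlap.
Lemma~\ref{lem:indep} applies to two events with different $j$, and there are $O(Q^6)$ such pairs.
Hence $Y$ has mean $\bar Y\le\mu$ and variance $O(\mu)$, for some $\mu\asymp G/q$ independent of $\mathsf t$.
Where $Y>2\mu$ we have $Y\le2(Y-\bar Y)^2/\mu$. Therefore $\int_{N_{\mathsf t}>2\mu}N_{\mathsf t}=O(1)$.

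Call a move $\gamma$ with tag $\mathsf t$ \emph{usable} at $z\in D_\gamma$ if $N_{\mathsf t}(\gamma z)\le2\mu$.
Since moves preserve area and there are $O(q)$ tags, the number of unusable moves at a point has mean $O(q)$.
So outside a set of area $O(q/G)=O(1/q)$, each point has $\gtrsim G$ usable moves of each type.

\emph{Passing to cells.} The sides of the polygons $\gamma D_\gamma$ lie on $O(Q^{32})$ lines.
Discard a cell of level $4$ in $B_i$ if some move brings it within one cell diameter of one of these lines.
The discarded cells lie within $O(\Lambda^{-3})$ of $O(Q^{64})$ lines, so they have area $O(Q^{-29})$.
On each remaining cell the set of usable moves is constant.
Call the cell good if this set has $\gtrsim G$ moves of each type, and assign these moves to it.
A cell of $B_{i+1}$ reached in this way meets none of the lines, so the indicator function of every $\gamma D_\gamma$ is constant on it.
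It is therefore reached by at most $2\mu$ moves of each type and tag.
\end{proof}

\subsection{Growth of entropy}\label{ss:entropy}

\subsubsection{Setup}
Let $Z$ be a random vanishing cycle, with finitely many values, sitting in $B_i$.
Write $Z_r$ for its cell of level $r$, and $H$ for Shannon entropy. The \emph{deficiency}
\[
d(r)=2r-H(Z_r)/\log\Lambda
\]
is nonnegative and nondecreasing in $r$.
For the set given by Lemma~\ref{lem:init} it vanishes for $r\le n$.
We show that under random moves it spreads to coarser scales only diffusively. So we can make many more than $n$ moves before the bad cells matter.
Below, $o(1)$ refers to $L\to\infty$ and is uniform in $r$.

\subsubsection{Conditioning on the good cells}\label{sss:cond}
Let $\beta$ be the probability that $Z_4$ is not good. For any function $F$ of $Z$,
\[
H(F)\le\log2+(1-\beta)H(F\mid\text{good})+\beta H(F\mid\text{not good}).
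\]
Taking $F=Z_4$ gives $\beta\le C_1d(4)+o(1)$ for a constant $C_1$.
Taking $F=Z_r$ shows that after conditioning on the good event, the deficiency is at most $(d(r)+o(1))/(1-\beta)$.
Taking $F=Z$ shows that the conditioning lowers $H(Z)$ by at most $\log2+\beta\log\#\operatorname{supp}Z$.

\subsubsection{A random move}
Now assume that $Z_4$ is always good.
Choose a type by a fair coin. Choose $\gamma$ uniformly among the moves of that type assigned to $Z_4$, and put $Z'=\gamma Z$.
Given $Z_4$, the move $\gamma$ is independent of $Z$.
Proposition~\ref{prop:good} and Lemma~\ref{lem:tags}(1) give
\[
H(\gamma\mid Z)\ge\log G-O(1),\quad H(\gamma\mid Z'_4)\le\log G+O(1),\quad H(\gamma\mid Z')\le\log(G/q)+O(1).
\]
The pairs $(Z,\gamma)$ and $(Z',\gamma)$ determine each other, so
\begin{equation}\label{eq:gain}
H(Z')\ge H(Z)+\log q-O(1).
\end{equation}

Let $r\ge5$. The pair $(Z'_r,\gamma)$ leaves $O(1)$ possibilities for $Z_{r-1}$. Hence
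\begin{align*}
H(Z'_r)&\ge H(Z'_r,Z_{r-1},\gamma)-\log G-O(1)\\
&\ge H(Z_{r-1})+H(Z'_r\mid Z_{r-1},\gamma)-O(1).
\end{align*}
Let $\gamma_1,\gamma_2$ be fixed moves of types $1$ and $2$.
By \S\ref{sss:movedef}, the first rows of their linear parts have norm $\asymp\Lambda$ and make an angle $\asymp1$.
So the two cells $(\gamma_1Z)_r$ and $(\gamma_2Z)_r$ together leave $O(1)$ possibilities for $Z_{r+1}$.
Apply subadditivity of entropy conditionally on each value of $Z_{r-1}$, and average over $\gamma_1,\gamma_2$.
This gives $2H(Z'_r\mid Z_{r-1},\gamma)\ge H(Z_{r+1}\mid Z_{r-1})-O(1)$.
Thus the deficiency $d'$ of $Z'$ satisfies
\begin{equation}\label{eq:slice}
d'(r)\le\tfrac12\big(d(r-1)+d(r+1)\big)+o(1)\quad(r\ge5),\qquad d'(4)\le d'(5).
\end{equation}

\subsubsection{End of the proof of Theorem~\ref{thm:trans}}
A \emph{round} consists of conditioning on the good cells and then making a random move.
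Start with $Z$ uniform on the vanishing cycles of Lemma~\ref{lem:init}, one for each cell of level $n$. Then $d(r)=2\max(0,r-n)$.
After any number of rounds independent of $L$, all values of $Z$ have norm at most $L^2$ once $L$ is large. So
\begin{equation}\label{eq:ceiling}
H(Z)\le\log\#\operatorname{supp}Z\le C_2\,n\log Q,
\end{equation}
where $C_2$ depends only on $\Gamma$ and $\eta$.

Fix $\theta=\kappa/(10C_2)$. Then take $n$ large, and finally take $L$ large.
The function $\Phi(r)=\cosh(\theta(r-\frac92))$ satisfies
\[
\Phi\ge1,\qquad\Phi(4)=\Phi(5),\qquad\tfrac12\big(\Phi(r-1)+\Phi(r+1)\big)=\Phi(r)\cosh\theta\le e^{\theta^2/2}\Phi(r).
\]
We claim that after $m\le n/(4\theta)$ rounds,
\[
d(r)\le e^{m\theta^2-\theta n/2}\,\Phi(r)\qquad\text{for all }r\ge4 .
\]
For large $n$ this holds when $m=0$.
If it holds for $m$, then in the next round $\beta\le C_1\Phi(4)e^{-\theta n/4}+o(1)$, so $(1-\beta)^{-1}\le e^{\theta^2/4}$.
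Now \S\ref{sss:cond} and \eqref{eq:slice} give the claim for $m+1$.

The same bound on $\beta$ gives $\beta C_2n\le\kappa/4$ in each round.
By \S\ref{sss:cond} and \eqref{eq:gain}, each round therefore increases $H(Z)$ by at least $\frac\kappa2\log Q$.
After $\lfloor n/(4\theta)\rfloor$ rounds we obtain $H(Z)>C_2\,n\log Q$, contradicting \eqref{eq:ceiling}. \qed

\begin{thebibliography}{BeHe}

\bibitem[Be]{Be} A.~F. Beardon, \emph{The exponent of convergence of Poincar\'e series}, Proc. London Math. Soc. 18 (1968).

\bibitem[BeHe]{BeHe} T.~B\'enard and W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv preprint (2024).

\bibitem[BM]{BM} Y.~Benoist and S.~Miquel, \emph{Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math. J. 169 (2020).

\bibitem[BH]{BH} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

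\bibitem[BT]{BT} C.~Brav and H.~Thomas, \emph{Thin monodromy in $\Sp(4)$}, Compos. Math. 150 (2014).

\bibitem[Fi]{Fi} S.~Filip, \emph{Uniformization of some weight 3 variations of Hodge structure, Anosov representations, and Lyapunov exponents}, arXiv:2110.07533.

\bibitem[FF]{FF} S.~Filip and C.~Fougeron, \emph{A cyclotomic family of thin hypergeometric monodromy groups in $\Sp_4(\bR)$}, arXiv:2106.09181.

\bibitem[Kn]{Kn} A.~W. Knapp, \emph{Doubly generated Fuchsian groups}, Michigan Math. J. 15 (1968).

\bibitem[Oh]{Oh} H.~Oh, \emph{Discrete subgroups generated by lattices in opposite horospherical subgroups}, J. Algebra 203 (1998).

\bibitem[Sh]{Sh} H.~Shimizu, \emph{On discontinuous groups operating on the product of the upper half planes}, Ann. of Math. 77 (1963).

\bibitem[Si]{Si} S.~Singh, \emph{Arithmeticity of four hypergeometric monodromy groups associated to Calabi--Yau threefolds}, Int. Math. Res. Not. (2015).

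\bibitem[SV]{SV} S.~Singh and T.~N. Venkataramana, \emph{Arithmeticity of certain symplectic hypergeometric groups}, Duke Math. J. 163 (2014).

\end{thebibliography}

\end{document}
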